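\documentclass[11pt,oneside]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\fS}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\supp}{supp}

\title[Maximal operators along thin Cantor sets]{Fractional powers and maximal operators along Cantor sets of arbitrarily small dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

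\begin{abstract}
For a probability measure $\mu$ on the line we consider
\[
\cM_\mu f(x)=\sup_{t>0}\Big|\int f(x+ty)\,d\mu(y)\Big|.
\]
For every $\alpha\in(0,1)$ we construct a measure on a subset of $[1,2]$ of dimension $\alpha$ for which $\cM_\mu$ is bounded on $L^p(\R)$ when $p>1+1/\alpha$. This is impossible for $p<1/\alpha$, and earlier constructions required $\alpha>1/2$. We also give explicit examples and self-similar examples of arbitrarily small dimension. The same method shows that Marstrand's projection theorem holds in almost every direction with respect to any Ahlfors regular measure. The proofs combine exponential sums with fractional power phases, decoupling, and Sobolev embedding in the dilation parameter.
\end{abstract}

\maketitle

\section{Introduction}

The operators under study and the main result are as follows.

\begin{definition}
For a compactly supported Borel probability measure $\mu$ on $\R$ and a Schwartz function $f$, let
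\[
A^\mu_tf(x)=\int f(x+ty)\,d\mu(y),\qquad \cM_\mu f(x)=\sup_{t>0}|A_t^\mu f(x)|.
\]
\end{definition}

\begin{theorem}\label{main}
For every $\alpha\in(0,1)$ there is a probability measure $\mu$, whose support $E\subseteq[1,2]$ has Hausdorff and box dimension $\alpha$, such that
\begin{equation}\label{mainest}
\|\cM_\mu f\|_{L^p(\R)}\le C_{\alpha,p}\|f\|_{L^p(\R)}\qquad\text{for all }p\in(1+1/\alpha,\infty).
\end{equation}
\end{theorem}

Stein \cite{St} and Bourgain \cite{Bo1} proved $L^p$ bounds for maximal averages over dilates of spheres and circles. On the line there is no curvature to exploit. Nevertheless, \L aba and Pramanik \cite{LP} obtained $L^p$ bounds for random Cantor measures of any dimension greater than $2/3$, answering a question of Aversa and Preiss on differentiation. Shmerkin and Suomala \cite{SS} reached every dimension greater than $1/2$, with bounds on $L^2$. Both proofs estimate intersections of affine copies of the Cantor set.

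For smaller dimensions the closest result is due to \L aba \cite{La}. Given $p\ge2$, $\alpha>2/p$ and $\delta>0$, she used decoupling to construct measures of dimension less than $\alpha$ whose maximal operator maps the Sobolev space $L^p_\delta$ to $L^p$. As far as we know, it has remained open whether any measure on a set of dimension at most $1/2$ satisfies \eqref{mainest} for some finite $p$.

Theorem~\ref{main} settles this question, with an exponent that is within $1$ of the best possible; see Section~\ref{remarks}. The next theorem supplies concrete examples. We call a compactly supported probability measure $\sigma$ on $\R$ \emph{regular} if, for some $s\in(0,1]$,
\[
\sigma([y-r,y+r])\simeq r^s\qquad\text{for all }y\in\supp\sigma\text{ and }0<r\le1.
\]
For $\lambda\in(0,1/2)$, the law $\nu_\lambda$ of $\sum_{n\ge0}\pm\lambda^n$, with independent fair signs, is regular with $s=\log2/\log(1/\lambda)$.

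\begin{theorem}\label{conv}
Let $\sigma$ be regular, and let $\tau$ be a compactly supported probability measure with $|\widehat\tau(\xi)|\lesssim|\xi|^{-\beta}$ for some $\beta>0$. Then $\cM_{\sigma*\tau}$ is bounded on $L^p(\R)$ for all sufficiently large $p$. In particular, this holds for the following measures.
\begin{enumerate}
\item[(i)] The measures $\nu_\lambda*\tau_L$, where $\lambda\in(0,1/2)$, $12\le L<\infty$ and $\tau_L$ is given explicitly in Definition~\ref{deftau}. Their supports have dimension at most $\log2/\log(1/\lambda)+4/L$.
\item[(ii)] The measures $\nu_\lambda$, for all $\lambda\in(0,1/2)$ outside a set of Hausdorff dimension zero.
\end{enumerate}
\end{theorem}

Without the factor $\tau$ the argument still gives sharp information on dimension. Let $\pi_y(x,t)=x+ty$, which is a multiple of the orthogonal projection of $\R^2$ in the direction $(1,y)$.

\begin{theorem}\label{proj}
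Let $\sigma$ be regular and let $\Gamma\subseteq\R^2$ be a Borel set. Then
\[
\dim_H\pi_y(\Gamma)=\min\{1,\dim_H\Gamma\}\qquad\text{for $\sigma$-a.e. }y.
\]
If $\dim_H\Gamma>1$, then $\pi_y(\Gamma)$ has positive Lebesgue measure for $\sigma$-a.e. $y$.
\end{theorem}

For Lebesgue measure this is Marstrand's theorem. Its exceptional set of directions can have dimension close to one; see \cite[Chapter 5]{Ma}. Small sets of directions are known to suffice when $\Gamma$ itself has some regularity \cite{FS,Or}. In Theorem~\ref{proj} the set $\Gamma$ is arbitrary.

Hochman \cite{Ho2} asked whether a set containing a scaled copy of the middle-third Cantor set about every point of an interval must have dimension one. He proved that its dimension exceeds that of the Cantor set. Theorem~\ref{proj} gives an affirmative answer.

\begin{corollary}\label{copies}
Let $\sigma$ be regular and let $X,Y\subseteq\R$. If for every $x\in X$ there is $t>0$ with $x+t\supp\sigma\subseteq Y$, then $\dim_HY\ge\dim_HX$.
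\end{corollary}

\subsection{Strategy of the proofs}
The use of fractional powers comes from the work of Daskalakis and Fragkos \cite{DF} on discrete Carleson operators with phases $\lambda\lfloor|n|^c\rfloor$. Their argument rests on two observations. First, exponential sums with fractional power phases have only one major arc, and away from it they save a small power. Second, this saving is too weak to pay for Sobolev embedding in the parameter, but it suffices once a separate argument has discarded almost all parameter values.

We give two similar tasks to the two factors of a convolution $\mu=\sigma*\tau$. At frequency $R$, Sobolev embedding in $t$ costs $R^{1/q}$ on $L^q$. The factor $\sigma$ does the discarding: its averages gain almost $R^{-1/q}$ in $L^q(dx\,dt)$. The factor $\tau$ is built from the points $n^c$. It saves a little more for each fixed $t$, and can be chosen with support of dimension zero. Splitting a measure into a factor that is almost good enough and a factor with Fourier decay is an idea of Shmerkin \cite{Sh}.

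The estimate for $\sigma$ is based on \L aba's iteration \cite{La}; see also \cite{LW}. Together with $\tau$ it gives the range $p\ge2/\alpha$. To reach $p>1+1/\alpha$ we carry a weight through the iteration and then use the positivity of $A_t^\sigma$. The weighted inequality is a relative of refined decoupling \cite{GIOW}. For a general regular measure, each step of the iteration is supplied by a $TT^*$ argument and a flattening lemma. The passage from space-time estimates to maximal and geometric statements follows \cite{MSS,Wo}.

Section~2 constructs $\tau$, and Section~3 contains the decoupling. In Section~4 we treat regular measures and prove Theorem~\ref{proj}. Section~5 applies Sobolev embedding and proves Theorem~\ref{conv}. Section~6 completes the proof of Theorem~\ref{main}.

\subsection{Remarks on the range of exponents}\label{remarks}
Suppose that $\mu$ is supported in $[1,2]$ and satisfies the inequality \eqref{mainest} for some $p$. Let $f\ge0$ be a bump function of width $O(r)$ which equals $1$ on $[-2r,2r]$. For $y_0\in[1,2]$ and $x\in[-2,-1]$, the choice $t=-x/y_0$ gives $\cM_\mu f(x)\ge\mu([y_0-r,y_0+r])$. Hence $\mu([y_0-r,y_0+r])\lesssim r^{1/p}$, and $\dim_H\supp\mu\ge1/p$.

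Thus $p\ge1/\alpha$ is necessary in Theorem~\ref{main}. For $\alpha\le1/2$ we do not decide the range $1/\alpha\le p\le1+1/\alpha$. For $\alpha>1/2$ the exponents in \cite{SS} are better than ours.

By monotone convergence, \eqref{mainest} extends to nonnegative lower semicontinuous functions. The usual consequences follow. Every Borel $f\in L^p$ satisfies $A_t^\mu f\to f$ almost everywhere as $t\to0$. Also, a set containing a dilate of $E$ about each point of a set of positive measure cannot be Lebesgue null.

\subsection{Notation}
We write $X\lesssim Y$ for $X\le CY$, and $X\simeq Y$ if also $Y\lesssim X$. We put $e(x)=e^{2\pi ix}$ and $\widehat\mu(\xi)=\int e(-\xi y)\,d\mu(y)$. The \emph{spectrum} of a function is the support of its Fourier transform.

Fix an even smooth $\varphi$ with $\mathbf 1_{[-1,1]}\le\varphi\le\mathbf 1_{[-2,2]}$. Let $S_j$ be the operator with multiplier $\varphi(2^{-j}\xi)$, and let
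\[
P_j=S_j-S_{j-1},\qquad \widetilde P_j=S_{j+1}-S_{j-2},
\]
so that $\widetilde P_jP_j=P_j$. Fix a Schwartz function $\chi\ge0$ with spectrum in $[-1,1]$ and with $\chi\ge1$ on $[-2,2]$. Finally, let
\[
\cN_\mu f=\sup_{1\le t\le2}|A_t^\mu f|.
\]

\section{Fractional Powers and Exponential Sum Estimates}

Fix $c\in(1,2)$. In this section implied constants depend only on $c$. We use van der Corput's estimate in the following form \cite[Theorem 5.13]{Ti}. Let $k\ge4$ and $K=2^{k-1}$. If $\phi$ is real and smooth, with $\lambda\le|\phi^{(k)}|\le H\lambda$ on $[N,2N]$, then
\begin{equation}\label{vdc}
\Big|\frac1N\sum_{N<n\le2N}e(\phi(n))\Big|\lesssim H^{2/K}\lambda^{1/(2K-2)}+N^{-2/K}\lambda^{-1/(2K-2)},
\end{equation}
with a constant independent of $k$.

\begin{lemma}\label{expsum}
If $N\ge2$ is an integer, $U\ge3$ and $N^3\le|\theta|\le N^U$, then
\[
\Big|\frac1N\sum_{N<n\le2N}e\big(\theta(n/N)^c\big)\Big|\lesssim N^{-2^{-U-3}}.
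\]
\end{lemma}

\begin{proof}
Choose the integer $k$ with $N^{-3/2}<|\theta|N^{-k}\le N^{-1/2}$. Then $4\le k\le U+2$. The number $b_k=|c(c-1)\cdots(c-k+1)|$ satisfies $1\lesssim b_k\le2k!$.

Apply \eqref{vdc} to $\phi(x)=\theta(x/N)^c$, with $\lambda=|\theta|N^{-k}b_k2^{-k}$ and $H=2^k$. The factors $H^{2/K}$ and $(b_k2^{-k})^{\pm1/(2K-2)}$ are bounded uniformly in $k$. The average is therefore
\[
\lesssim N^{-1/(4K-4)}+N^{-2/K+3/(4K-4)}\lesssim N^{-1/(4K)},
\]
and $4K\le2^{U+3}$.
\end{proof}

So $N$ points give cancellation at all frequencies from $N^3$ up to an arbitrarily large power of $N$. A very thin set can therefore serve every frequency.

\begin{definition}\label{deftau}
Let $L\in[12,\infty]$. For $k\ge4$, put $L_k=L$ if $L<\infty$, and $L_k=\max\{12,k/12\}$ if $L=\infty$. Set
\[
R_k=2^{2^k},\qquad N_k=\lceil R_k^{1/L_k}\rceil.
\]
Let $\tau_L$ be the law of
\[
\sum_{k\ge4}R_k^{-1/2}(n_k/N_k)^c,\]
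where the $n_k$ are independent and uniformly distributed on the integers in $(N_k,2N_k]$.
\end{definition}

\begin{proposition}\label{tau}
The support of $\tau_L$ lies in $[0,1/2]$ and has upper box dimension at most $4/L$, where $4/\infty=0$. For $|\xi|\ge2$,
\[
|\widehat{\tau_L}(\xi)|\lesssim|\xi|^{-8^{-L}}\quad(L<\infty),\qquad
|\widehat{\tau_\infty}(\xi)|\lesssim2^{-(\log_2|\xi|)^{3/4}}.
\]
\end{proposition}

\begin{proof}
The $k$-th summand lies in $[0,4R_k^{-1/2}]$, which gives the first assertion. If $R_{k+1}^{-1/2}\le r<R_k^{-1/2}$, the support is covered by $\prod_{i\le k}N_i$ intervals of length $8r$. Its upper box dimension is thus at most
\[
\limsup_{k\to\infty}\,2^{1-k}\sum_{4\le i\le k}(1+2^i/L_i)\le4/L.
\]

Now let $R_k\le|\xi|\le R_{k+1}=R_k^2$. The number $\theta=-\xi R_k^{-1/2}$ satisfies
\[
N_k^3\le8R_k^{1/4}\le R_k^{1/2}\le|\theta|\le R_k^{3/2}\le N_k^{3L_k/2}.
\]
Keep only the $k$-th factor of $\widehat{\tau_L}$. Since $N_k\ge|\xi|^{1/(2L_k)}$, Lemma~\ref{expsum} yields
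\[
|\widehat{\tau_L}(\xi)|\lesssim N_k^{-2^{-3L_k/2-3}}\le|\xi|^{-8^{-L_k}}.
\]
When $L=\infty$ and $k\ge144$, we have $8^{-L_k}=2^{-k/4}\ge(\log_2|\xi|)^{-1/4}$. Bounded frequencies only affect the constants.
\end{proof}

\section{Weighted Decoupling and Space-Time Estimates}

Fix $q\in[2,\infty)$ and put $\kappa=q/2-1$. Call a function $G>0$ on $\R$ \emph{$r$-flat} if
\[
G(x+u)\le(1+r|u|)^2G(x)\qquad\text{for all }x,u\in\R.
\]
Averages of $r$-flat functions are $r$-flat. For a positive weight $G$ on $\R$ or $\R^2$, write
\[
\|F\|_{q,G}=\Big(\int|F|^qG^{-\kappa}\Big)^{1/q}.
\]
Since $2\kappa<q$, an $r$-flat weight satisfies $\|F(\cdot-u)\|_{q,G}\le(1+r|u|)\|F\|_{q,G}$. Hence
\begin{equation}\label{young}
\|F*\phi\|_{q,G}\le\|F\|_{q,G}\int|\phi(u)|(1+r|u|)\,du.
\end{equation}
We also record that, on any probability space, H\"older's inequality gives
\begin{equation}\label{holder}
(\E|F|^2)^{q/2}\le(\E G)^\kappa\,\E\big(|F|^qG^{-\kappa}\big).
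\end{equation}

\begin{lemma}\label{onestep}
Let $w_i>0$ be finitely many weights with sum $1$, and let $\lambda_i\in\R$. Suppose that
\begin{equation}\label{ext}
\Big\|\sum_iw_ia_ie(\lambda_iu)\Big\|_{L^q([0,1],du)}\le\Lambda\Big(\sum_iw_i|a_i|^2\Big)^{1/2}
\end{equation}
for all complex $a_i$. Let $F_i$ be bounded with spectrum in $[\lambda_i-B,\lambda_i+B]$, and let $G_i$ be $B$-flat. Then $F=\sum w_iF_i$ and $G=\sum w_iG_i$ satisfy
\[
\|F\|_{q,G}^q\le(C\Lambda)^q\sum_iw_i\|F_i\|_{q,G_i}^q,
\]
where $C$ depends only on $B$.
\end{lemma}

\begin{proof}
Write $F_i(t)=e(\lambda_it)H_i(t)$. On functions with spectrum in $[-B,B]$, differentiation is convolution with a fixed Schwartz function. By \eqref{young},
\[
\|H_i^{(m)}\|_{q,G_i}\le C_1^m\|F_i\|_{q,G_i},\qquad C_1=C_1(B).
\]
Since $G$ is $B$-flat,
\[
\|F\|_{q,G}^q\le(1+B)^q\int_\R G(v)^{-\kappa}\int_0^1|F(v+u)|^q\,du\,dv.
\]
The functions $H_i$ are entire, so
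\[
F(v+u)=\sum_{m\ge0}\frac{u^m}{m!}\sum_iw_i\,e(\lambda_iv)H_i^{(m)}(v)\,e(\lambda_iu).
\]
Use the triangle inequality in $m$, then \eqref{ext} for each $v$, and then \eqref{holder}. This gives
\begin{align*}
\|F\|_{q,G}
&\le(1+B)\Lambda\sum_{m\ge0}\frac1{m!}\Big(\int G^{-\kappa}\Big(\sum_iw_i|H_i^{(m)}|^2\Big)^{q/2}\Big)^{1/q}\\
&\le(1+B)e^{C_1}\Lambda\Big(\sum_iw_i\|F_i\|_{q,G_i}^q\Big)^{1/q}.\qedhere
\end{align*}
\end{proof}

Note that \eqref{ext} is preserved when all the $\lambda_i$ are translated by the same number, or all change sign.

\begin{definition}
Let $\sigma$ be a compactly supported probability measure, and let $B\ge1$. A \emph{tree} for $\sigma$ consists of scales $1=\ell_0>\ell_1>\cdots$ and nested finite Borel partitions $\cQ_0,\cQ_1,\dots$ of $\supp\sigma$, up to null sets. We require that $\cQ_0$ has one element, and that each $Q\in\cQ_k$ has positive measure and lies within distance $B\ell_k$ of a chosen point $y_Q$.

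For $k\ge1$, let $\Lambda_k$ be the least constant such that \eqref{ext} holds for every $Q\in\cQ_{k-1}$. Here the index runs over the children $Q'\in\cQ_k$ of $Q$, and
\[
w_{Q'}=\sigma(Q')/\sigma(Q),\qquad\lambda_{Q'}=y_{Q'}/\ell_k.
\]
\end{definition}

An \emph{$R$-family}, for $R\ge1$, is a jointly measurable family $(f_y)_{y\in\supp\sigma}$ which is bounded in $L^q(\R)$ and has spectra in $\{R/2\le|\xi|\le2R\}$. To it we associate
\begin{equation}\label{defF}
F(x,t)=\chi(t)\int f_y(x+ty)\,d\sigma(y).
\end{equation}
Let $\fS_q(\sigma,R)$ be the least constant such that all $R$-families satisfy
\[
\|F\|_{L^q(\R^2)}\le\fS_q(\sigma,R)\,R^{-1/q}\sup_y\|f_y\|_q.
\]

The next proposition estimates this constant when $g\equiv1$. General weights are needed only in Section~6.

\begin{proposition}\label{spacetime}
Let $\sigma$ have a tree. Suppose that $R\ell_n\ge1$, and that $M\ge1$ satisfies $\ell_{k-1}/\ell_k\le M$ for $1\le k\le n$. Let $g$ be bounded and $(R/M)$-flat, and put $G(x,t)=A_t^\sigma g(x)$. Then every $R$-family satisfies
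\[
\|F\|_{q,G}\lesssim M\prod_{k=1}^n(C\Lambda_k)\,\sup_y\|f_y\|_{q,g}.
\]
Here $C$ depends only on $B$, and the implied constant is absolute.
\end{proposition}

\begin{proof}
Use a smooth partition of unity to split the frequencies into $O(M)$ intervals of length $R/M$. By \eqref{young}, each piece of $f_y$ has norm $O(\|f_y\|_{q,g})$. At the cost of the factor $M$, we may assume that all spectra lie in one interval $J$, with $|J|\le R/M$ and $J\subseteq\{R/2\le|\xi|\le2R\}$. Fix $\xi_0\in J$.

Define $F_Q$ and $G_Q$ as $F$ and $G$ were defined, with $\sigma$ replaced by its normalized restriction $\sigma_Q$ to $Q$. Let $1\le k\le n$ and $Q\in\cQ_{k-1}$. Then
\[
F_Q=\sum_{Q'}w_{Q'}F_{Q'},\qquad G_Q=\sum_{Q'}w_{Q'}G_{Q'},
\]
the sums being over the children of $Q$. For fixed $x$, consider the function
\[
t\longmapsto F_{Q'}(x-ty_Q,t)=\chi(t)\int f_y\big(x+t(y-y_Q)\big)\,d\sigma_{Q'}(y).
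\]
Put $\rho=|\xi_0|\ell_k$, so that $1\le R\ell_k\le2\rho$. For $\xi\in J$ and $y\in Q'$,
\begin{align*}
|\xi(y-y_Q)-\xi_0(y_{Q'}-y_Q)|
&\le|\xi-\xi_0||y-y_Q|+|\xi_0||y-y_{Q'}|\\
&\le\frac RM\,B\ell_{k-1}+B\rho\le3B\rho.
\end{align*}
Taking the factor $\chi$ into account, the function has spectrum within $(3B+2)\rho$ of $\xi_0(y_{Q'}-y_Q)$. Moreover $t\mapsto G_{Q'}(x-ty_Q,t)$ is $2B\rho$-flat, because $(R/M)|y-y_Q|\le2B\rho$ on $Q$.

After dilating $t$ by $\rho$, Lemma~\ref{onestep} applies with frequencies $\pm(y_{Q'}-y_Q)/\ell_k$ and with $3B+2$ in place of $B$. Integrate its conclusion in $x$. The shear $(x,t)\mapsto(x-ty_Q,t)$ preserves Lebesgue measure, so
\[
\|F_Q\|_{q,G_Q}^q\le(C\Lambda_k)^q\sum_{Q'}w_{Q'}\|F_{Q'}\|_{q,G_{Q'}}^q.
\]
Iterate this for $k=1,\dots,n$. For $Q\in\cQ_n$, Cauchy--Schwarz and \eqref{holder} give
\[
|F_Q(x,t)|^qG_Q(x,t)^{-\kappa}\le\chi(t)^q\int|f_y(x+ty)|^qg(x+ty)^{-\kappa}\,d\sigma_Q(y).
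\]
Hence $\|F_Q\|_{q,G_Q}\le\|\chi\|_q\sup_y\|f_y\|_{q,g}$, which finishes the proof.
\end{proof}

\section{Regular Measures and the Projection Theorem}

In this section $\sigma$ is regular with exponent $s$, and constants may depend on $\sigma$. Christ's construction of dyadic cubes \cite[Theorem 11]{Ch}, with generations repeated as needed, gives the following. There are $B\ge1$ and nested finite Borel partitions $\cD_0,\cD_1,\dots$ of $\supp\sigma$, up to null sets, such that $\cD_0$ has one element and
\[
\operatorname{diam}Q\le B2^{-m},\qquad\sigma(Q)\ge B^{-1}2^{-ms}\qquad(Q\in\cD_m).
\]
Every interval $I$ satisfies $\sigma(I)\lesssim|I|^s$. So, for $Q\in\cD_m$, intervals of length a small fixed multiple of $2^{-m}$ have $\sigma_Q$-measure at most $1/2$. In particular,
\begin{equation}\label{var}
\operatorname{Var}(\sigma_Q)\gtrsim4^{-m}\qquad(Q\in\cD_m).
\end{equation}

We need a flattening lemma of the type proved in \cite{RS,Kh}, with constants uniform over the cubes. A direct proof, using the central limit theorem scale by scale as in \cite{Ho1}, is given at the end of the section.

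\begin{lemma}\label{flat}
For every $\eps\in(0,1)$ there are an integer $h\ge1$ and a constant $C$ with the following property. Let $Q\in\cD_m$, let $Y_1,\dots,Y_{2h}$ be independent with law $\sigma_Q$, and put $Z=2^m\sum_{i=1}^{2h}(-1)^iY_i$. Then
\[
\E(1+M|Z|)^{-1}\le CM^{-1+\eps}\qquad\text{for all }M\ge1.
\]
\end{lemma}

\begin{proposition}\label{regular}
For every $\eps\in(0,1)$ there is $q\in[2,\infty)$ such that $\fS_q(\sigma,R)\lesssim_\eps R^{\eps/q}$ for all $R\ge1$.
\end{proposition}

\begin{proof}
Take $h$ from Lemma~\ref{flat} with $\eps/2$ in place of $\eps$, and let $q=4h$. For $M=2^b$, use the tree with $\cQ_k=\cD_{bk}$, $\ell_k=M^{-k}$ and any points $y_Q\in Q$.

Fix $Q\in\cQ_{k-1}$, and let $T\colon\ell^2(w)\to L^q([0,1])$ be the operator on the left of \eqref{ext}. Then $TT^*$ has kernel $\Phi(u-v)$, where
\[
\Phi(u)=\sum_{Q'}w_{Q'}e(uy_{Q'}/\ell_k).
\]
Young's inequality gives $\|T\|^2\le\|\Phi\|_{L^{q/2}([-1,1])}$.

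In the notation of Lemma~\ref{flat}, let $Y_i'$ be the point $y_{Q'}$ of the child $Q'$ containing $Y_i$, and let $Z'=\ell_k^{-1}\sum(-1)^iY_i'$. Then $|\Phi(u)|^{2h}=\E e(uZ')$ and $|Z'-MZ|\le2hB$. Therefore
\begin{align*}
\|T\|^q\le\int_{-1}^1|\Phi|^{2h}
&\le2\,\E\int_{-2}^2\big(1-|u|/2\big)e(uZ')\,du\\
&\lesssim\E(1+|Z'|)^{-1}\lesssim_\eps M^{-1+\eps/2}.
\end{align*}
The constants do not depend on $M$, $k$ or $Q$. Fix $M$ so large that $(C\Lambda_k)^q\le M^{-1+\eps}$ for all $k$, with $C$ as in Proposition~\ref{spacetime}. That proposition, with $g\equiv1$ and $n=\lfloor\log R/\log M\rfloor$, gives the result.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{proj}]
The upper bound for the dimension is trivial. Let $0<a<\dim_H\Gamma$. By Frostman's lemma, $\Gamma$ carries a probability measure $\nu$ giving mass $O(r^a)$ to every disc of radius $r$. After a translation we may assume that $\nu$ is supported in the unit disc. Let $\nu_y$ be its image under $\pi_y$. Fix $\eps\in(0,1)$, take $q$ from Proposition~\ref{regular}, and let $q'$ be the conjugate exponent.

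For $j\ge1$, choose $h_y$ measurably in $y$, with $\|h_y\|_q\le1$ and
\[
\int h_y\,P_j\nu_y=\|P_j\nu_y\|_{q'}.
\]
Then $f_y=P_jh_y$ is an $R$-family with $R=2^j$. The function $F$ in \eqref{defF} has spectrum in a disc of radius $O(R)$. So $F=F*\phi_R$, where $\phi_R=R^2\phi(R\,\cdot)$ for a fixed even Schwartz function $\phi$ on $\R^2$.

We have $|F|^q\lesssim|F|^q*|\phi_R|$ and $\|\nu*|\phi_R|\|_\infty\lesssim R^{2-a}$. Since $\chi(t)\ge1$ on $\supp\nu$, it follows that
\begin{equation}\label{projest}
\int\|P_j\nu_y\|_{q'}\,d\sigma(y)\le\int|F|\,d\nu
\lesssim R^{(2-a)/q}\|F\|_q\lesssim2^{j(1-a+\eps)/q}.
\end{equation}

If $a>1$, take $\eps<a-1$ and sum over $j$. Then $\nu_y$ has a density in $L^{q'}$ for $\sigma$-a.e. $y$, and $\pi_y(\Gamma)$ has positive measure.

If $a\le1$, take $\eps<a/3$. By \eqref{projest}, for $\sigma$-a.e. $y$ we have
\[
\|S_j\nu_y\|_{q'}\lesssim_y2^{j(1-a+2\eps)/q}\qquad(j\ge1).
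\]
Fix such a $y$. Let $U$ be a union of $N$ dyadic intervals of length $2^{-j}$, with left endpoints $x_i$. The function $u(x)=\sum_i\chi(2^j(x-x_i))$ majorizes $\mathbf 1_U$, has spectrum in $[-2^j,2^j]$, and satisfies $\|u\|_q\lesssim(N2^{-j})^{1/q}$. Thus
\[
\nu_y(U)\le\int u\,S_j\nu_y\lesssim_y\big(N2^{-j(a-2\eps)}\big)^{1/q}.
\]
Suppose that $\dim_H\pi_y(\Gamma)<a-3\eps$. Then for every $j_0$ this set can be covered using at most $2^{j(a-3\eps)}$ dyadic intervals of length $2^{-j}$ for each $j\ge j_0$. This gives $1\lesssim_y\sum_{j\ge j_0}2^{-j\eps/q}$, which is false for large $j_0$. To finish, let $\eps\to0$ and $a\to\dim_H\Gamma$ along sequences.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{copies}]
Enlarge $Y$ to a $G_\delta$ set of the same dimension. Since $\supp\sigma$ is compact,
\[
\Gamma=\{(x,t):x+t\supp\sigma\subseteq Y\}
\]
is also a $G_\delta$ set. Its projection to the first coordinate contains $X$, so $\dim_H\Gamma\ge\dim_HX$. Since $\pi_y(\Gamma)\subseteq Y$ for every $y\in\supp\sigma$, Theorem~\ref{proj} applies.
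\end{proof}

It remains to prove the flattening lemma.

\begin{proof}[Proof of Lemma~\ref{flat}]
Let $\gamma=1-\eps/2$. Let $K=2^b$ be large, and put $h=K^2$ and $r_j=K^{1-j}$. Until $K$ is chosen, all constants are independent of it.

Let $\mathcal F_j$ be the $\sigma$-algebra recording which cube of $\cD_{m+jb}$ contains each $Y_i$, and let $Z_j=\E(Z\mid\mathcal F_j)$. Then $Z_0=0$.

Condition on $\mathcal F_j$ and put $D=(Z_{j+1}-Z_j)/r_j$. This is a sum of $2K^2$ independent variables of mean zero, each bounded by $B/K$. By \eqref{var} and the law of total variance, each has variance at least
\[
c_0K^{-2}-B^2K^{-4}\ge\tfrac12c_0K^{-2}
\]
for a constant $c_0>0$, provided $K$ is large. The Berry--Esseen theorem and Hoeffding's inequality give
\[
\mathbb P(D\in I)\lesssim|I|+K^{-1},\qquad\mathbb P(|D|>u)\le2e^{-u^2/(4B^2)}
\]
for all intervals $I$ and all $u>0$.

Fix $\gamma'\in(\gamma,1)$. Summing the first bound over dyadic intervals about $-z$ shows that $\E(|z+D|+K^{-1})^{-\gamma'}\lesssim1$, uniformly in $z\in\R$. We claim that
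\begin{equation}\label{drift}
\E(|z+D|+K^{-1})^{-\gamma}\le C_2(|z|+1)^{-\gamma}\qquad(z\in\R).
\end{equation}
For $|z|\le2$ this follows from the preceding bound. For $|z|>2$, the event $|D|\le|z|/2$ contributes at most $(|z|/2)^{-\gamma}$. By H\"older's inequality, its complement contributes
\[
\lesssim\mathbb P(|D|>|z|/2)^{1-\gamma/\gamma'}\lesssim|z|^{-\gamma}.
\]
This proves \eqref{drift}.

Taking $z=Z_j/r_j$ in \eqref{drift} and iterating, we obtain
\[
\E(|Z_j|+r_j)^{-\gamma}\le C_2^j.
\]
Now fix $K$ so that also $C_2\le K^{\eps/2}$. Let $j$ be the least integer with $r_j\le1/M$, so that $K^j\le K^2M$. Since $|Z-Z_j|\le2BKr_j$, we have $|Z_j|+r_j\le3BK(|Z|+1/M)$. Consequently
\[
\E(1+M|Z|)^{-1}\le M^{-\gamma}\,\E(|Z|+1/M)^{-\gamma}\lesssim_KM^{-\gamma+\eps/2}=M^{-1+\eps}.\qedhere
\]
\end{proof}

\section{Reducing the Maximal Theorems to Space-Time Estimates}

We now combine the two factors. As in \cite{DF}, the exponential sum saving is not needed for the derivative term in the Sobolev inequality. Constants in this section may depend on the exponents and on the sizes of the supports.

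\begin{proposition}\label{sobolev}
Let $\sigma,\tau$ be compactly supported probability measures, let $q\in[2,\infty)$, and put $b_j=\sup_{|\xi|\ge2^{j-2}}|\widehat\tau(\xi)|$. Then
\[
\|\cN_{\sigma*\tau}P_jf\|_q\lesssim\fS_q(\sigma,2^j)\,b_j^{1/q}\,\|f\|_q\qquad(j\ge1).
\]
\end{proposition}

\begin{proof}
Let $\|f\|_q=1$, $R=2^j$ and $\fS=\fS_q(\sigma,R)$. Put $H(x,t)=A_t^{\sigma*\tau}P_jf(x)$. Norms of $H$ and $\partial_tH$ are taken over $\R\times[1,2]$.

For $t\in[1,2]$, the operator $A_t^\tau\widetilde P_j$ has norm at most $b_j$ on $L^2$ and norm $O(1)$ on $L^\infty$. Its norm on $L^q$ is therefore $O(b_j^{2/q})$. Since $H(\cdot,t)=A_t^\tau\widetilde P_jA_t^\sigma P_jf$, we get
\[
\|H\|_q\lesssim b_j^{2/q}\,\fS R^{-1/q}.
\]
Next,
\[
\partial_tH(x,t)=\iint(y+z)(P_jf)'(x+tz+ty)\,d\sigma(y)\,d\tau(z).
\]
For fixed $z$, the functions $f_y=(y+z)(P_jf)'$ form an $R$-family with $L^q$ norms $O(R)$. The shear $x\mapsto x+tz$ preserves measure, so Minkowski's inequality gives
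\[
\|\partial_tH\|_q\lesssim\fS R^{1-1/q}.
\]
By the fundamental theorem of calculus and H\"older's inequality,
\[
\int_\R\sup_{1\le t\le2}|H(x,t)|^q\,dx
\le\|H\|_q^q+q\|H\|_q^{q-1}\|\partial_tH\|_q
\lesssim\fS^qb_j^{2(q-1)/q}\le\fS^qb_j.\qedhere
\]
\end{proof}

The passage to all $t>0$ is standard.

\begin{lemma}\label{global}
Let $p\in[2,\infty)$. If $\|\cN_\mu P_jf\|_p\le a_j\|f\|_p$ for $j\ge1$, and $\sum_ja_j<\infty$, then $\cM_\mu$ is bounded on $L^p(\R)$.
\end{lemma}

\begin{proof}
For $t\in[2^k,2^{k+1}]$, write $f=S_{-k}f+\sum_{j\ge1}P_{j-k}f$. The function $|A_t^\mu S_{-k}f|$ is bounded by a constant times the Hardy--Littlewood maximal function of $f$. By scaling,
\[
\Big\|\sup_k\sup_{2^k\le t\le2^{k+1}}|A_t^\mu P_{j-k}f|\Big\|_p^p
\le a_j^p\sum_{k\in\mathbb Z}\|\widetilde P_{j-k}f\|_p^p\lesssim a_j^p\|f\|_p^p.
\]
The last inequality follows by interpolation between $p=2$ and $p=\infty$. Take $p$-th roots and sum over $j$.
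\end{proof}

We shall interpolate estimates for $f\mapsto\cN_\mu P_jf$. This is legitimate by the Riesz--Thorin theorem after linearizing the supremum. On $L^\infty$ the norm of this operator is $O(1)$.

\begin{proof}[Proof of Theorem~\ref{conv}]
We may assume $\beta\le1$. Take $q$ from Proposition~\ref{regular} with $\eps=\beta/2$. Proposition~\ref{sobolev} gives
\[
\|\cN_{\sigma*\tau}P_jf\|_q\lesssim2^{-j\beta/(2q)}\|f\|_q.
\]
Interpolation with $L^\infty$ and Lemma~\ref{global} prove the main assertion for all $p\in[q,\infty)$.

Part (i) now follows from Proposition~\ref{tau}, since upper box dimension is subadditive under sums of sets.

For (ii) we use the Erd\H os--Kahane theorem: for all $\lambda\in(0,1)$ outside a set of Hausdorff dimension zero, $|\widehat{\nu_\lambda}(\xi)|\lesssim|\xi|^{-\beta}$ for some $\beta=\beta(\lambda)>0$; see \cite{Sh}. Separating even and odd indices writes $\nu_\lambda$ as the convolution of $\nu_{\lambda^2}$ with a dilate of $\nu_{\lambda^2}$. The first factor is regular. The second has power decay for all $\lambda$ outside a set of dimension zero.
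\end{proof}

\section{Concluding the Proof of Theorem~\ref{main}}

Fix $\alpha\in(0,1)$ and put
\[
q=\frac2\alpha,\qquad\kappa=\frac q2-1,\qquad p_0=q-\kappa=1+\frac1\alpha.
\]
Then $2<p_0<q$. Constants may now depend on $\alpha$.

Bourgain's $\Lambda(q)$ theorem \cite[Theorem 1]{Bo2} gives, for every $k\ge1$, a set $D_k\subseteq\{0,\dots,2^k-1\}$ with $|D_k|=\lceil2^{k\alpha}\rceil$ such that
\[
\Big\|\sum_{d\in D_k}a_de(du)\Big\|_{L^q([0,1])}\le C_q\Big(\sum_{d\in D_k}|a_d|^2\Big)^{1/2}
\]
for all complex $a_d$. Let $\ell_n=2^{-n(n+1)/2}$. Let $\sigma$ be the law of
\[
2+\sum_{k\ge1}d_k\ell_k,
\]
where the $d_k$ are independent and uniform on $D_k$. This measure has no atoms and is supported in $[2,3]$.

The intervals $[y_Q,y_Q+\ell_n)$, with $y_Q=2+\sum_{k\le n}d_k\ell_k$, define a tree with $B=1$. Its constants satisfy
\[
\Lambda_k\le C_q|D_k|^{-1/2}\le C_q2^{-k/q}.
\]
The intervals of generation $n$ have equal masses, and their number lies between $\ell_n^{-\alpha}$ and $2^n\ell_n^{-\alpha}$. Also $\log\ell_{n+1}/\log\ell_n\to1$. By counting and the mass distribution principle, $\supp\sigma$ has Hausdorff and box dimension $\alpha$.

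For $R=2^j$ with $j\ge1$, let $n$ be the largest integer with $R\ell_n\ge1$, and let $M=2^n$. Then $n\le\sqrt{2j}$ and $\ell_n<2^{n+1}/R$. The factor in Proposition~\ref{spacetime} therefore satisfies
\begin{equation}\label{loss}
M\prod_{k=1}^n(C\Lambda_k)\le e^{C'\sqrt j}R^{-1/q}.
\end{equation}
In particular,
\begin{equation}\label{Sq}
\fS_q(\sigma,2^j)\lesssim e^{C'\sqrt j}.
\end{equation}

Together with the measure $\tau_\infty$, this handles $p\ge q$. For smaller exponents we need the following consequence of the weighted estimate.

\begin{proposition}\label{positive}
Let $\sigma'$ be any translate of $\sigma$ supported in $[-4,4]$. Then
\[
\|\cN_{\sigma'}P_jf\|_{p_0}\le e^{C\sqrt j}\|f\|_{p_0}\qquad(j\ge1),
\]
with $C$ independent of the translate.
\end{proposition}

\begin{proof}
Write $\cN=\cN_{\sigma'}$, $A_t=A_t^{\sigma'}$ and $p=p_0$. The constant $C$ may change from line to line. Translating the tree does not affect \eqref{loss}.

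Let $\omega_r(x)=r(1+r|x|)^{-2}$. For $f\ne0$ in $L^p$, the function $|f|*\omega_r$ is bounded and $r$-flat, and its $L^p$ norm is $O(\|f\|_p)$.

Let $\mathcal B_j$ be the least constant, at least $1$, such that $\|\cN f\|_p\le\mathcal B_j\|f\|_p$ for all $f\in L^p$ with spectrum in $[-2^j,2^j]$. These constants are nondecreasing in $j$. They are finite, because such $f$ satisfy $|f|\lesssim|f|*\omega_{2^j}$, and hence
\[
\cN f\lesssim4^j\,|f|*\omega_{2^j}.
\]
Similarly, $\|\cN S_0f\|_p\lesssim\|f\|_p$ for every $f\in L^p$.

Now fix any $f$ with $\|f\|_p=1$. Take $R$, $n$ and $M$ as in \eqref{loss}, and put
\[
r=R/M,\qquad g=|f|*\omega_r,\qquad F(x,t)=\chi(t)A_tP_jf(x),\qquad G(x,t)=A_tg(x).
\]
The kernel of $P_j$ is $O(M\omega_r)$, so $|P_jf|\lesssim Mg$. Since $q-\kappa=p$,
\[
\|P_jf\|_{q,g}^q\lesssim M^q\int g^p\lesssim M^q.
\]
Proposition~\ref{spacetime} and \eqref{loss} give
\begin{equation}\label{weighted}
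\iint|F|^qG^{-\kappa}\,dx\,dt\le e^{C\sqrt j}R^{-1}.
\end{equation}

For fixed $x$, the function $F(x,\cdot)$ has spectrum in $[-9R,9R]$, and $G(x,\cdot)$ is $4R$-flat. Write $F(x,\cdot)=F(x,\cdot)*\phi_R$, where $\phi_R=R\phi(R\,\cdot)$ for a fixed Schwartz function $\phi$. Then, for every $t$,
\begin{align*}
|F(x,t)|^qG(x,t)^{-\kappa}
&\lesssim\int|F(x,t-u)|^qG(x,t-u)^{-\kappa}(1+4R|u|)^{2\kappa}|\phi_R(u)|\,du\\
&\lesssim R\int|F(x,v)|^qG(x,v)^{-\kappa}\,dv.
\end{align*}
On $[1,2]$ we have $\chi\ge1$ and $G(x,t)\le\cN g(x)$. So \eqref{weighted} implies
\[
\int(\cN P_jf)^q(\cN g)^{-\kappa}\,dx\le e^{C\sqrt j}.
\]
H\"older's inequality, with exponents $q/p$ and $q/\kappa$, now yields
\[
\|\cN P_jf\|_p\le e^{C\sqrt j}\|\cN g\|_p^{\kappa/q}.
\]

Since $g$ is $r$-flat, $g\lesssim g*\chi_r$, where $\chi_r=r\chi(r\,\cdot)$. The right side has spectrum in $[-2^j,2^j]$ and $L^p$ norm $O(1)$. Positivity of $A_t$ gives $\|\cN g\|_p\lesssim\mathcal B_j$. As $\kappa/q<1/2$, we conclude that for all $f\in L^p$
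\begin{equation}\label{boot}
\|\cN P_jf\|_p\le e^{C\sqrt j}\,\mathcal B_j^{1/2}\|f\|_p.
\end{equation}

A function with spectrum in $[-2^j,2^j]$ equals $S_0f+\sum_{i=1}^jP_if$. Hence \eqref{boot} implies
\[
\mathcal B_j\lesssim j\,e^{C\sqrt j}\,\mathcal B_j^{1/2}.
\]
Because $\mathcal B_j$ is finite, $\mathcal B_j\lesssim j^2e^{2C\sqrt j}$. Substituting this into \eqref{boot} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Let $\mu_0=\sigma*\tau_\infty$, where $\tau_\infty$ is constructed with $c=3/2$. Its support is $\supp\sigma+\supp\tau_\infty\subseteq[2,7/2]$. This set contains a translate of $\supp\sigma$, and by Proposition~\ref{tau} it has upper box dimension at most $\alpha$. Its Hausdorff and box dimensions therefore both equal $\alpha$.

Propositions~\ref{tau} and~\ref{sobolev}, together with \eqref{Sq}, give
\[
\|\cN_{\mu_0}P_jf\|_q\lesssim e^{C\sqrt j-\delta j^{3/4}}\|f\|_q
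\]
for some $\delta>0$. On the other hand, $\mu_0$ is an average of translates of $\sigma$ supported in $[2,4]$. By Minkowski's inequality and Proposition~\ref{positive},
\[
\|\cN_{\mu_0}P_jf\|_{p_0}\le e^{C\sqrt j}\|f\|_{p_0}.
\]
Interpolate the $L^q$ estimate with this one when $p<q$, and with the $L^\infty$ estimate when $p>q$. For every $p\in(p_0,\infty)$ we obtain $\delta_p>0$ such that
\[
\|\cN_{\mu_0}P_jf\|_p\lesssim_pe^{C\sqrt j-\delta_pj^{3/4}}\|f\|_p.
\]
These bounds are summable in $j$, so $\cM_{\mu_0}$ is bounded on $L^p(\R)$ by Lemma~\ref{global}.

Finally, let $\mu$ be the image of $\mu_0$ under $y\mapsto y/2$. It is supported in $[1,2]$, its support has dimension $\alpha$, and $\cM_\mu=\cM_{\mu_0}$.
\end{proof}

\end{document}
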